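\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{\bf Theorem}
\newtheorem{lemma}[theorem]{\bf Lemma}
\newtheorem{corollary}[theorem]{\bf Corollary}

\begin{document}

\title{On sets of points with few directions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that if $n$ points of the real or complex plane, no three collinear, determine $m\leqslant \frac{11}{10}n-9$ directions, then they are vertices of an affinely regular $m$-gon. This establishes a conjecture of Jamison in a range linear in $n$. The conclusion fails for $m=\frac{3}{2}n$.
\end{abstract}

\section{Introduction}

Let $\mathbb K$ denote $\mathbb R$ or $\mathbb C$. A set $S$ of points of $\mathbb K^2$ {\em determines} a direction if some line in that direction contains two points of $S$. A {\em $k$-secant} is a line containing exactly $k$ points of $S$, and $S$ is an {\em arc} if it has no three collinear points. An {\em affinely regular $m$-gon} is the image of
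$$
\{(\cos (2\pi j/m),\sin (2\pi j/m)) \ | \ j=1,\ldots,m\}
$$
under an invertible affine map of $\mathbb K^2$. It is an arc which determines $m$ directions.

P. Ungar \cite{Ungar} proved that $n$ non-collinear points of $\mathbb R^2$ determine at least $n-1$ directions. In 1986, R. E. Jamison \cite{Jamison} showed that a real arc of size $n$ determines at least $n$ directions, with equality only for affinely regular $n$-gons, and conjectured that arcs with slightly more directions arise by deleting vertices from such polygons. C. Pilatte \cite{Pilatte} proved this for $n+1$ directions and $n \geqslant 7$. An addendum to \cite{Pilatte} goes further, using the structure theorem of B. Green and T. Tao \cite{GT}. That theorem describes real sets with at most $Kn$ ordinary lines when $n \geqslant \exp\exp(CK^C)$, so it applies to an arc with $m$ directions when $m-n$ is at most a small power of $\log\log n$.

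The general form of the conjecture, see \cite{Pilatte}, says that an arc of size $n$ with $m \leqslant 2n-c$ directions, where $c$ is a constant, lies in an affinely regular $m$-gon. This range is too large. Two regular $v$-gons inscribed in the same circle, one rotated by an irrational multiple of $\pi$ from the other, have $2v$ points and determine $3v$ directions, and they lie in no affinely regular polygon. Thus the conjecture can only hold throughout a range contained in $m<\frac32 n$. We prove that it does hold in a range of this order of magnitude. To our knowledge, no range linear in $n$ was known.

\begin{theorem} \label{main}
Let $S$ be an arc of $n$ points in $\mathbb K^2$ which determines $m$ directions. If $m \leqslant \frac{11}{10}n-9$ then $S$ is contained in an affinely regular $m$-gon.
\end{theorem}

We do not determine the best constant: the range between $\frac{11}{10}n-9$ and $\frac32 n$ remains open.

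The method also allows a positive proportion of exceptional pairs. For a set $D$ of directions, a {\em $D$-bisecant} is a $2$-secant whose direction is in $D$.

\begin{theorem} \label{robust}
For every $\delta>0$ there is an $\varepsilon>0$ with the following property. Let $S$ be a set of $n \geqslant 1/\varepsilon$ points in $\mathbb K^2$, let $D$ be a set of at most $(\frac{11}{10}-\delta)n$ directions, and let $b$ be the number of pairs of points of $S$ not joined by a $D$-bisecant. If $b \leqslant \varepsilon n^2$ then all but at most $5\sqrt b$ points of $S$ lie in an affinely regular polygon with fewer than $\frac32 n$ vertices.
\end{theorem}

A consequence, Corollary~\ref{ordinary}, is a structure theorem for sets with up to $\varepsilon n^2$ ordinary lines in which one line carries about half of the points. Theorems~\ref{main} and~\ref{robust} are also related to the conjecture of G. Elekes \cite{Elekes} that a large set of $n$ points with $O(n)$ directions has many points on a conic.

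Our starting point is B. Segre's lemma of tangents, from which Segre \cite{Segre} obtained an algebraic envelope containing the tangents to an arc in a finite plane. F. Wettl \cite{Wettl} applied the lemma to arcs of size $n$ with $n$ directions in finite planes of odd order, see also \cite{KS}, and A. Blokhuis, \'A. Seress and H. A. Wilbrink \cite{BSW} constructed an envelope for long secants. We use the idea of S. Ball and B. Csajb\'ok \cite{BC}, who record both the tangents and the long secants at a point in one quotient of forms, scaled so that its values at two points differ only in sign. Here the set of directions takes over the role of the finite field, and the sign makes the lines dual to the points of $S$ lift to pairwise disjoint rational curves on a double plane. The logarithmic Bogomolov--Miyaoka--Yau inequality limits the number of such curves. Bounding disjoint rational curves in this way is due to Y. Miyaoka \cite{Miyaoka}, and the use of Chern number inequalities for line arrangements is due to F. Hirzebruch \cite{Hirzebruch}.

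\section{Arcs with few directions.}

Up to and including Lemma~\ref{large} we work over $\mathbb C$. Regarding a real set as a complex one changes neither its collinearities nor its number of directions.

Let $S$ be any set of $n$ points in $\mathbb C^2$, let $D$ be a set of $m$ directions, and put
$$
t=m-n+1.
$$
Let $\mathbb P^2$ be the dual projective plane, with coordinates $X=(X_1,X_2,X_3)$, and write $V(f)$ for the zero set of a form $f$. For $x=(x_1,x_2) \in S$, let
$$
L_x(X)=x_1X_1+x_2X_2+X_3, \qquad \ell_x=V(L_x).
$$
We identify a $k$-secant with the corresponding point of $\mathbb P^2$, which lies on exactly $k$ of the lines $\ell_x$. Let $P_{xy}$ denote the point $\ell_x \cap \ell_y$. Homogeneous functions are evaluated at a point by means of one fixed representative vector.

Represent each direction in $D$ by a vector $(u_1,u_2)$, and let $h(X)$ be the product of the $m$ linear forms $u_1X_1+u_2X_2$. For $x \in S$, define the non-zero rational function
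$$
T_x=\frac{h}{\prod_{y \in S \setminus \{x\}} L_y}\ \Bigg|_{\ell_x},
$$
which is homogeneous of degree $t$ on $\ell_x$.

On $\ell_x$ we have $L_y=L_y-L_x$, and $L_y-L_x$ is the linear form in $X_1,X_2$ belonging to the direction $y-x$. Hence the zeros of $T_x$ are the $1$-secants through $x$ with direction in $D$. Each pole of $T_x$ is a $k$-secant, $k \geqslant 2$, which is not a $D$-bisecant, and its order is at most $k-1$. The function $T_x$ is the analogue of the quotient $f_x/g_x$ in \cite{BC}, and the following is its lemma of tangents.

\begin{lemma} \label{segre}
If $x$ and $y$ are joined by a $D$-bisecant then $T_x$ and $T_y$ are finite and non-zero at $P_{xy}$, and
$$
T_x(P_{xy})=-T_y(P_{xy}).
$$
\end{lemma}

\begin{proof}
We can write $h=(L_y-L_x)h_0$, where $h_0(P_{xy}) \neq 0$. The product $F_0$ of the forms $L_z$, $z \in S \setminus \{x,y\}$, is also non-zero at $P_{xy}$. Now $T_x=h_0/F_0$ on $\ell_x$, whereas $T_y=-h_0/F_0$ on $\ell_y$.
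\end{proof}

A {\em contact system of degree $a \geqslant 0$} on a subset $S'$ of $S$ consists of a square-free form $A(X)$ of degree $2a$ and, for each $x \in S'$, a non-zero form $\phi_x$ of degree $a$ on $\ell_x$, such that
$$
A|_{\ell_x}=\phi_x^2.
$$
A pair $\{x,y\} \subseteq S'$ is {\em separated} if $\phi_x(P_{xy})=-\phi_y(P_{xy}) \neq 0$. In that case $P_{xy} \not\in V(A)$. A contact system on $S'$ restricts to one on any subset of $S'$.

\begin{lemma} \label{envelope}
For each $x \in S$, let $f_x$ be a form of degree $d$ on $\ell_x$, and suppose that $S'=\{x \in S \ | \ f_x \neq 0\}$ is not empty. Suppose that every $k$-secant $P$ with $k \geqslant 2$ satisfies one of the following.
\begin{enumerate}
\item[(i)] $k=2$, $P=P_{xy}$ and $f_x(P)=-f_y(P)$.
\item[(ii)] $f_x$ vanishes to order at least $k-1$ at $P$, whenever $P \in \ell_x$.
\end{enumerate}
Then there is a contact system on $S'$, of degree at most $d$, in which $\{x,y\}$ is separated whenever $f_x(P_{xy}) \neq 0$.
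\end{lemma}

\begin{proof}
Let $\mathcal L$ be the reduced curve which is the union of the lines $\ell_x$, $x \in S$. We claim that the forms $f_x^2$ define a section of $\mathcal O_{\mathcal L}(2d)$. It is enough to check this in an affine chart around each $k$-secant $P$ with $k \geqslant 2$.

In case (ii), let $\Pi_x$ be the product of the $k-1$ forms $L_y$, $y \neq x$, which vanish at $P$. For each $\ell_x$ through $P$ there is a polynomial $g_x$ such that $f_x^2=g_x\Pi_x$ on $\ell_x$. The sum of the $k$ polynomials $g_x\Pi_x$ restricts to $f_x^2$ on each of these lines. In case (i), the same argument applies after subtracting the common value $f_x(P)^2=f_y(P)^2$. This proves the claim.

Since $H^1(\mathbb P^2,\mathcal O(2d-n))=0$, there is a form $\Phi$ of degree $2d$ with $\Phi|_{\ell_x}=f_x^2$ for all $x \in S$. It is non-zero, so we can write $\Phi=AB^2$ with $A$ square-free, of degree $2a \leqslant 2d$. For $x \in S'$, the restriction of $B$ to $\ell_x$ is non-zero, and we put $\phi_x=f_x/B|_{\ell_x}$. Its square is $A|_{\ell_x}$, so $\phi_x$ is a non-zero form of degree $a$.

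If $f_x(P_{xy}) \neq 0$ then (i) holds at $P_{xy}$, and $B(P_{xy}) \neq 0$ since $\Phi(P_{xy}) \neq 0$. Hence $\{x,y\}$ is separated.
\end{proof}

We want to show that the contact system obtained from the functions $T_x$ has degree one. We first treat the degrees below three.

\begin{lemma} \label{small}
Suppose that $S'$ has a contact system of degree $a \leqslant 2$, and that $73$ of the points of $S'$ are pairwise separated. Then $S'$ is contained in a non-degenerate conic.
\end{lemma}

\begin{proof}
If $a=0$ then we have three non-zero constants, any two of which are opposite, which is impossible.

No point of $V(A)$ lies on two of the $73$ lines $\ell_x$. Moreover, all intersection multiplicities of $\ell_x$ with $V(A)$ are even. Thus, if $\ell_x$ avoids the singular points of $V(A)$, then it is tangent to $V(A)$ wherever they meet, and $V(A)$ has no linear component.

Suppose $a=2$. A reduced plane curve of degree $r$ has at most $\binom r2$ singular points, so at least $67$ of the lines avoid the singular points of $V(A)$. Each of these is tangent to $V(A)$ at two points, or has contact of order four at one point. By biduality, it is a point of the dual curve with two branches in the first case, and with a branch of multiplicity three in the second. However, the dual curve is reduced and has degree at most $12$, so it has at most $66$ singular points, a contradiction.

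Hence $a=1$. The conic $V(A)$ has at most one singular point, so one of the lines avoids its singular points, and $V(A)$ is non-degenerate. For every $x \in S'$ the form $A|_{\ell_x}$ is a square, so $\ell_x$ is tangent to $V(A)$ and $x$ lies on the dual conic.
\end{proof}

For the other degrees we need the logarithmic Bogomolov--Miyaoka--Yau inequality. The version below is due to Miyaoka \cite{Miyaoka}, extending work of F. Sakai \cite{Sakai}, and is a special case of \cite[Theorem 0.1]{Langer}. We denote the topological Euler characteristic by $e$.

\begin{theorem} \label{bmy}
Let $Z$ be a smooth connected complex projective surface, and let $\Theta$ be a reduced divisor on $Z$ with simple normal crossings. If a positive multiple of $K_Z+\Theta$ is linearly equivalent to an effective divisor, then
$$
(K_Z+\Theta)^2 \leqslant 3\,e(Z \setminus \Theta).
$$
\end{theorem}

\begin{lemma} \label{large}
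If a set $S'$ of $N$ points has a contact system of degree $a \geqslant 1$, in which exactly $s$ pairs are not separated, then
$$
(a-2)N \leqslant 10a^2+18+6s.
$$
\end{lemma}

\begin{proof}
Let $\Sigma$ be the set of points $P_{xy}$ for which $\{x,y\} \subseteq S'$ is not separated.

We construct a smooth model of the double plane $w^2=A(X)$, starting from $\mathbb P^2$ and the branch curve $V(A)$. Whenever we blow up a point at which the current branch curve has multiplicity $\mu \geqslant 0$, we take as the new branch curve its total transform minus $2\lfloor \mu/2 \rfloor$ times the exceptional curve. This is again reduced. First blow up the points of $\Sigma$. Then blow up singular points of the branch curve until it is smooth. This second stage is the canonical resolution of a double cover, and it terminates, see \cite[III.7 and V.22]{BHPV}.

Let $Y$ be the resulting surface and let $\Delta$ be the smooth branch curve. Let $H$ be the pull-back to $Y$ of the class of a line. For the $j$-th blow-up, let $E_j$ be the total transform on $Y$ of the exceptional curve, and let $d_j$ be the value of $\lfloor \mu/2 \rfloor$. The classes $H,E_1,E_2,\ldots$ are mutually orthogonal, $H^2=1$, $E_j^2=-1$, and
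$$
K_Y=-3H+\sum E_j, \qquad \Delta \sim 2M, \qquad \mbox{where } M=aH-\sum d_jE_j.
$$
Let $\pi:Z \rightarrow Y$ be the double cover branched along $\Delta$. It is smooth, and it is connected since $A$ is not a square. Away from the blown-up points it coincides with $w^2=A(X)$. We have $K_Z=\pi^*(K_Y+M)$. By adjunction $e(\Delta)=-\Delta \cdot (\Delta+K_Y)$, and so
\begin{equation} \label{euler}
e(Z)=2e(Y)-e(\Delta)=4a^2-6a+6-2\sum (d_j-1)(2d_j+1).
\end{equation}

For $x \in S'$, let $C_x$ be the strict transform on $Z$ of the curve $w=\phi_x$ lying over $\ell_x$. The map $\pi$ is finite and birational from $C_x$ onto the strict transform of $\ell_x$, so it is an isomorphism between them, and $C_x$ is a smooth rational curve.

The curves $C_x$ are pairwise disjoint. Indeed, if $P_{xy} \in \Sigma$ then the strict transforms of $\ell_x$ and $\ell_y$ are disjoint. If $P_{xy} \not\in \Sigma$ then $\{x,y\}$ is separated. In this case $P_{xy}$ is not on $V(A)$ and is never blown up, and $C_x$ and $C_y$ pass through different points above it.

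Let $k_j$ be the number of lines $\ell_x$, $x \in S'$, whose strict transform passes through the centre of the $j$-th blow-up. After the first stage these strict transforms meet only off the branch curve. Therefore
\begin{equation} \label{second}
k_j \leqslant 1 \mbox{ and } d_j \geqslant 1 \mbox{ for every blow-up of the second stage.}
\end{equation}

Choose a smooth plane cubic which meets $V(A)$ and the lines $\ell_x$ transversally, and which avoids the blown-up points and the points of $V(A) \cap \ell_x$. Its preimage $G$ on $Z$ is a double cover of an elliptic curve branched at $6a$ points, so $G$ is smooth and $e(G)=-6a$. It meets each $C_x$ transversally in three points. Put
$$
C=\sum_{x \in S'} C_x, \qquad \Theta=G+C.
$$
Then $\Theta$ has simple normal crossings, and
$$
K_Z+G \sim \pi^*\Big(M+\sum E_j\Big)=\pi^*\Big(aH-\sum (d_j-1)E_j\Big).
$$
Since $2M \sim \Delta$, the class $2(K_Z+\Theta)$ is effective, and Theorem~\ref{bmy} applies.

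By the projection formula,
$$
(K_Z+G)^2=2a^2-2\sum (d_j-1)^2, \qquad (K_Z+G) \cdot C=aN-\sum k_j(d_j-1).
$$
As $C$ is a disjoint union of $N$ smooth rational curves, $(K_Z+C) \cdot C=-2N$, and so $(K_Z+G+C) \cdot C=N$. Adding these three quantities gives
$$
(K_Z+\Theta)^2=2a^2+(a+1)N-2\sum (d_j-1)^2-\sum k_j(d_j-1).
$$
On the other hand, $e(\Theta)=-6a+2N-3N$, so by \eqref{euler},
$$
e(Z \setminus \Theta)=4a^2+6+N-2\sum (d_j-1)(2d_j+1).
$$
Theorem~\ref{bmy} now gives
\begin{equation} \label{key}
(a-2)N \leqslant 10a^2+18+\sum (d_j-1)(k_j-10d_j-8).
\end{equation}

By \eqref{second}, the terms of the sum coming from the second stage are not positive. Consider a blow-up with centre $P \in \Sigma$, so that $k_j \geqslant 2$, and let $s_P \geqslant 1$ be the number of non-separated pairs with $P_{xy}=P$. If $d_j=0$ then its term is $8-k_j \leqslant 6s_P$. If $d_j \geqslant 1$ then $P \in V(A)$, so $s_P=\binom{k_j}{2}$, and its term is at most
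$$
(d_j-1)(k_j-10(d_j-1)) \leqslant k_j^2/40 \leqslant s_P.
$$
Hence the sum in \eqref{key} is at most $6s$.
\end{proof}

It remains to pass from a conic to a polygon, and we return to the field $\mathbb K$. A non-degenerate conic containing five points of $\mathbb K^2$ is defined over $\mathbb K$. After an affine change of coordinates over $\mathbb K$, it is the parabola $x_2=x_1^2$, the circle $x_1^2+x_2^2=1$ or, if $\mathbb K=\mathbb R$, the hyperbola $x_1x_2=1$. We identify its points in $\mathbb K^2$ with an abelian group $\Gamma$. For the parabola this is $(\mathbb K,+)$, via $x_1$. For the circle it is a subgroup of $\mathbb C^*$, via $x_1+ix_2$. For the real hyperbola it is $\mathbb R^*$, via $x_1$.

The chord joining $x$ and $y$ has slope $x_1+y_1$ on the parabola and $-1/(x_1y_1)$ on the hyperbola, and the circle is a hyperbola in the coordinates $x_1 \pm ix_2$. Thus, writing $\Gamma$ multiplicatively, the chords $\{x,y\}$ and $\{x',y'\}$ have the same direction if and only if $xy=x'y'$.

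The proof of the next lemma is Freiman's well-known argument for sets with doubling less than $\frac32$.

\begin{lemma} \label{coset}
Let $U$ be a finite subset of $\Gamma$ with at least three elements. Suppose that $|xU \cap yU|>\frac23|U|$ for all $x,y \in U$. Then $U$ is contained in a coset of a cyclic subgroup of order $v<\frac32|U|$, and this coset is an affinely regular $v$-gon.
\end{lemma}

\begin{proof}
Let $\Gamma_0=\{x/y \ | \ x,y \in U\}$. For $g \in \Gamma_0$ we have $|U \cap gU|>\frac23|U|$. Hence, for $g,g' \in \Gamma_0$, the sets $gU$ and $g'U$ intersect, and so $g/g' \in \Gamma_0$. Therefore $\Gamma_0$ is a finite subgroup, and one of its cosets contains $U$. Since
$$
\sum_{g \in \Gamma_0} |U \cap gU|=|U|^2,
$$
its order $v$ is less than $\frac32|U|$.

As $v \geqslant 3$, the conic is the circle and $\Gamma_0$ is the group of $v$-th roots of unity. Multiplication by an element of $\Gamma$ is then induced by an invertible linear map of $\mathbb K^2$, so each coset of $\Gamma_0$ is an affinely regular $v$-gon.
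\end{proof}

\begin{proof} (of Theorem~\ref{main})
Let $D$ be the set of directions determined by $S$. Any two points of $S$ are joined by a $D$-bisecant, so each $T_x$ is a non-zero form of degree $t \geqslant 0$. The hypothesis on $m$ says that
$$
n \geqslant 10t+80.
$$
By Lemma~\ref{segre} and Lemma~\ref{envelope}, applied with $f_x=T_x$, there is a contact system on $S$ of degree $a \leqslant t$ in which all pairs are separated.

If $a \geqslant 3$ then
\begin{equation} \label{numeric}
(a-2)(10a+80)=10a^2+60a-160 \geqslant 10a^2+20.
\end{equation}
Since $n \geqslant 10a+80$, this contradicts Lemma~\ref{large}. Hence $a \leqslant 2$, and Lemma~\ref{small} implies that $S$ is contained in a non-degenerate conic.

Regard $S$ as a subset of $\Gamma$. There are exactly $m$ products of two distinct elements of $S$, and for $x \in S$ the set $xS$ contains at least $n-1$ of them. Thus, for all $x,y \in S$,
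$$
|xS \cap yS| \geqslant 2(n-1)-m>\tfrac23 n.
$$
By Lemma~\ref{coset}, $S$ lies in an affinely regular $v$-gon $z\Gamma_0$, where $\Gamma_0$ is cyclic of order $v<\frac32 n$.

Each element of $z^2\Gamma_0$ equals $xy$ for at least $2n-v>2$ ordered pairs $(x,y)$ of elements of $S$, and at most two of these pairs have $x=y$. So the products of two distinct elements of $S$ fill the coset $z^2\Gamma_0$, and $v=m$.
\end{proof}

\section{Sets with long secants and few directions.}

Now let $S$ and $D$ be arbitrary, and let $b$ be the number of pairs of points of $S$ not joined by a $D$-bisecant. The functions $T_x$ may have poles, and $t$ may be negative. We remove all the poles at once by multiplying by a single ternary form, which preserves the sign in Lemma~\ref{segre}.

\begin{lemma} \label{poles}
Let $r=\lfloor \sqrt{8b} \rfloor$ and suppose that $r<n$. There is a subset $S'$ of $S$, of size at least $n-r$, with a contact system of degree at most $t+r$ in which at most $b+\frac12 nr$ pairs are not separated.
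\end{lemma}

\begin{proof}
Let $\mathcal B$ be the set of lines which contain at least two points of $S$ and are not $D$-bisecants. If $P \in \mathcal B$ is a $k_P$-secant, then $\sum_{P \in \mathcal B} \binom{k_P}{2}=b$.

Requiring a form to have multiplicity at least $2(k_P-1)$ at each $P \in \mathcal B$ imposes at most
$$
\sum_{P \in \mathcal B} (2k_P-1)(k_P-1) \leqslant 4b<\binom{r+2}{2}
$$
linear conditions. Hence there is a non-zero form $R$ of degree $r$ with these multiplicities.

Put $f_x=R|_{\ell_x}T_x$. The poles of $T_x$ lie in $\mathcal B$, and the pole at $P$ has order at most $k_P-1$. So $f_x$ is a form of degree $t+r$, and condition (ii) of Lemma~\ref{envelope} holds at every $P \in \mathcal B$. By Lemma~\ref{segre}, condition (i) holds at every $D$-bisecant. We have $f_x=0$ only if $L_x$ divides $R$, so Lemma~\ref{envelope} gives a contact system on a set $S'$ of at least $n-r$ points.

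If a pair $\{x,y\} \subseteq S'$ is joined by a $D$-bisecant and is not separated, then $R(P_{xy})=0$. For $x \in S'$, the form $R$ has at most $r$ zeros on $\ell_x$, so there are at most $\frac12 nr$ such pairs. At most $b$ other pairs are not separated.
\end{proof}

\begin{proof} (of Theorem~\ref{robust})
We may assume that $\delta \leqslant \frac{1}{10}$. Throughout, $\varepsilon$ is taken small enough in terms of $\delta$.

We have $r \leqslant 3\sqrt{\varepsilon}\,n$. Take the set $S'$ and the contact system given by Lemma~\ref{poles}. Its degree $a$ and its proportion $\rho$ of non-separated pairs satisfy
$$
a \leqslant (\tfrac{1}{10}-\delta)n+1+r, \qquad \rho \leqslant \Big(b+\tfrac12 nr\Big) \Big/ \binom{n-r}{2} \leqslant \frac{\delta}{13000}.
$$
By averaging, for each $N \leqslant |S'|$ there is a subset of $S'$ of size $N$ with at most $\rho\binom N2$ non-separated pairs.

Suppose $a \geqslant 3$, and put $N=\lceil (10+\delta)a \rceil+80$. Then $N \leqslant 38a$, and
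$$
N \leqslant (1-9\delta)n+11(1+r)+81 \leqslant n-r \leqslant |S'|.
$$
Applying Lemma~\ref{large} to such a subset of size $N$, we get
$$
(a-2)N \leqslant 10a^2+18+3\rho(38a)^2 \leqslant 10a^2+18+\tfrac13\delta a^2.
$$
But \eqref{numeric} gives
$$
(a-2)N \geqslant 10a^2+20+\delta a(a-2) \geqslant 10a^2+20+\tfrac13\delta a^2,
$$
a contradiction. Hence $a \leqslant 2$. Since $\rho\binom{73}{2}<1$, some $73$ points of $S'$ are pairwise separated. By Lemma~\ref{small}, $S'$ is contained in a non-degenerate conic.

At most $2\sqrt b$ points belong to more than $\sqrt b$ of the $b$ exceptional pairs. Delete these from $S'$, and call the remaining set $U$. Then
$$
|U| \geqslant n-\sqrt{8b}-2\sqrt b \geqslant n-5\sqrt b.
$$
Regard $U$ as a subset of $\Gamma$. At most $m$ elements of $\Gamma$ correspond to directions in $D$, and for $x \in U$ the set $xU$ contains at least $|U|-1-\sqrt b$ of them. Therefore, for all $x,y \in U$,
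$$
|xU \cap yU| \geqslant 2(|U|-1-\sqrt b)-m \geqslant \tfrac{9}{10}n-12\sqrt b-2>\tfrac23 n \geqslant \tfrac23|U|.
$$
The theorem follows from Lemma~\ref{coset}.
\end{proof}

An {\em ordinary line} of a set of points in the projective plane is a line containing exactly two of them. A regular polygon together with its directions, viewed as points at infinity, is B\"or\"oczky's example of a set with few ordinary lines, see \cite{GT}. The following is a converse which allows quadratically many ordinary lines.

\begin{corollary} \label{ordinary}
There is an $\varepsilon_0>0$ such that the following holds for $0<\varepsilon \leqslant \varepsilon_0$ and $n \geqslant 1/\varepsilon_0$. Let $S$ be a set of $n$ points in $\mathbb K^2$, and let $D$ be a finite set of at least $(1-\varepsilon)n$ points on the line at infinity. If $S \cup D$ has at most $\varepsilon n^2$ ordinary lines, then all but at most $8\sqrt{\varepsilon}\,n$ points of $S$ lie in an affinely regular polygon with fewer than $\frac32 n$ vertices.
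\end{corollary}

\begin{proof}
Let $m=|D|$. For $x \in S$, let $o_x$ be the number of $1$-secants through $x$ with direction in $D$, and let $u_x$ be the number of $D$-bisecants through $x$. These $1$-secants are ordinary lines of $S \cup D$, so $\sum o_x \leqslant \varepsilon n^2$. Since $m-o_x \leqslant n-1$ for every $x$, we have $m \leqslant (1+\varepsilon)n$.

Counting the points of $S$ on the lines through $x$ gives
$$
n-1 \geqslant u_x+2(m-o_x-u_x),
$$
and so
$$
n-1-u_x \leqslant 2(n-1-m+o_x) \leqslant 2(\varepsilon n+o_x).
$$
Summing over $x \in S$, we obtain $b \leqslant 2\varepsilon n^2$. Now apply Theorem~\ref{robust} with $\delta=\frac{1}{20}$.
\end{proof}

\end{document}
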